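# A quantitative dichotomy for isoperiodic foliations of invariant subvarieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ygouf proved that the isoperiodic leaves of a rank one invariant subvariety are all closed or all dense. We give a Hodge-theoretic criterion that decides, in every rank, whether the foliation has closed leaves or is ergodic. We then make the second alternative quantitative. In rank at least two, every ergodic real Rel flow is polynomially mixing. In rank one, every leaf becomes ε-dense within length O(log 1/ε).

## 1. Introduction

Let $\mathcal M$ be an invariant subvariety (affine invariant orbifold) of a stratum of translation surfaces $(X,\omega)$. We label the set $\Sigma$ of zeros and marked points, which amounts to passing to a finite cover. Let $\mathcal M_1$ be the unit area locus, $m$ its affine probability measure [EM], and $G=SL_2(\mathbb R)$.

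Period charts model $\mathcal M$ on $E\otimes\mathbb C$, where $E\subset H^1(X,\Sigma;\mathbb R)$. Let $p$ be the projection to absolute cohomology, and put
$$H=p(E),\qquad R=E\cap\ker p .$$
The rank of $\mathcal M$ is $k=\frac12\dim H$. The isoperiodic leaves are locally the translates of $R\otimes\mathbb C$. Each $v\in R$ defines an $m$-preserving *real Rel flow* $x\mapsto x+Tv$.

### Previous results

* Ygouf [Y1] proved that if $k=1$, the leaves are all closed or all dense, and that the foliation is ergodic in the second case. In [Y2] he gave a sufficient condition for density.
* Chaika and Weiss [CW, Theorem 1.2] proved the following in every rank. **For $v\ne0$, either the flow of $v$ is mixing of all orders, or $v$ lies in a subspace $Z\subset R$ such that all leaves of $Z\otimes\mathbb C$ are closed and almost all have finite volume.** They also gave a sufficient condition for mixing, which holds in strata. The measure classification they assumed is the subject of [BEFR].
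* Ergodicity and leaf closures of the full foliation have been studied in principal strata [McM, CDF, Ha] and in connected strata [W1, W2].

To my knowledge, no rate of mixing or of ergodicity was known for a real Rel flow on any stratum of genus at least two.

### New results

Let $\widehat H\subset H^1(X;\mathbb R)$ be the sum of $H$ and its Galois conjugates. It is the first cohomology of a polarized quotient $A_x$ of the Jacobian of $X$. Define the linear subspace
$$R_0=\{v\in R:\ \text{the Hodge structure on }\widehat H\text{ has derivative zero along }v\text{ at every point of }\mathcal M\}.$$

**Theorem 1 (any rank).** The flow of $v\in R$ is ergodic if and only if $v\notin R_0$. If $R_0=R$, every isoperiodic leaf is a closed algebraic subvariety, namely a connected component of a fibre of $x\mapsto(A_x,\omega)$. If $R_0\neq R$, the foliation is ergodic.

Lengths and distances refer to the Avila–Gouëzel–Yoccoz metric, recalled in §2. Write $\|f\|_{\rm Lip}$ for the supremum norm plus the Lipschitz constant. It is finite for $f\in C^1_c(\mathcal M_1)$.

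**Theorem 2 (main theorem).** Let $k\ge2$ and $v\in R\setminus R_0$. There are $C,\kappa>0$ such that, for all bounded Lipschitz $f,h$ and all $|T|\geq1$,
$$\left|\int f(x)\,h(x+Tv)\,dm-\int f\,dm\int h\,dm\right|\le C\,\|f\|_{\rm Lip}\|h\|_{\rm Lip}\,|T|^{-\kappa}.$$

**Theorem 3.** Let $k=1$ and $R_0\ne R$. For every compact $K\subset\mathcal M_1$ there is $C$ with the following property. For all $x,y\in K$ and $0<\varepsilon<1/2$, some leafwise path of length at most $C\log(1/\varepsilon)$ starts at $x$ and ends within $\varepsilon$ of $y$.

**Corollary.** On every component of every stratum of genus at least two without marked points, every nonzero real Rel flow is polynomially mixing.

*Proof.* Here $A_x$ is the Jacobian. If $v\in R_0$, Torelli's theorem shows that $(X,\omega)$ takes only countably many values along an orbit. Its relative periods are therefore constant, so $v=0$. ∎

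Theorem 1 uses [CW], and Theorem 3 applies the local spectral gap theorem of [BISG]. Theorem 2 is proved directly and, when $H=\widehat H$, does not use [CW] or [BEFR]. I do not obtain a mixing rate in rank one. I also do not decide whether $R_0$ always comes from moving the marked points or branch points of a cover.

The idea of Theorem 2 is as follows. Horizontal deformations of a surface form a local Heisenberg group whose commutators are the horocycle flow. We find a deformation that barely changes $f(x)$, and another that barely changes $h(x+Tv)$, whose commutator is a long horocycle arc. This use of a contact structure is in the spirit of Dolgopyat's and Liverani's work on Anosov flows.

## 2. Background

We work on the normalization of $\mathcal M$ and use orbifold charts without comment. Write $x=(a,b)$, where $a,b\in E$ are the classes of $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$. Let $\langle\cdot,\cdot\rangle$ be the intersection form, so $\langle a,b\rangle=1$ on $\mathcal M_1$. Put
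$$g_tx=(e^ta,e^{-t}b),\qquad u_sx=(a+sb,b),$$
and let $r_\theta$ denote rotation.

The endpoint of the straight segment from $x$ with velocity $w$ is written $x+w$. Cohomology classes are always carried by parallel transport along the evident path. Thus $g_t(x+w)=g_tx+e^tw$ for real $w$. Set
$$E^0_x=\{w\in E:\langle w,a\rangle=\langle w,b\rangle=0\},\qquad H^0_x=p(E^0_x)=E^0_x/R .$$
These bundles are flat along $G$-orbits and along isoperiodic leaves. We use the following known facts.

**(B1)** $\mathcal M$ is algebraic [F2]. The bundle $H$ is symplectic [AEM] and defined over a number field, and $\widehat H$ is the direct sum of its conjugates [Wr]. Each conjugate is a real sub-variation of Hodge structure [F1].

**(B2)** $\widehat H$ has no zero Lyapunov exponent [F3]. If $k\geq 2$, the top exponent $\lambda$ of $H^0$ satisfies $\lambda<1$ [Fo]. So $0<\lambda<1$, and the exponents of $E^0$ lie in $[-\lambda,\lambda]$.

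**(B3)** A measurable $G$-invariant subbundle of a tensor construction on $H^0$ is invariant under $Sp(H^0_x)$ at almost every $x$ [EFW, Theorem 1.2].

**(B4)** The representation of $G$ on $L^2_0(m)$ has a spectral gap [AG]. Hence, if $Q$ is convolution with a smooth compactly supported density on $G$, the norm of $Qg_tQ$ on $L^2_0$ tends to zero as $t\to\infty$.

Matrix coefficients of Lipschitz functions also decay polynomially. So for $\int f\,dm=0$, the averages $\mathsf A_Sf=\int_0^1f\circ u_{sS}\,ds$ satisfy, for some $c>0$,
$$\Big\|\sup_{|S|\ge L}|\mathsf A_Sf|\Big\|_2\ll L^{-c}\|f\|_{\rm Lip}.\tag{1}$$
To obtain the supremum, write $\mathsf A_Sf=\mathsf A_S\mathsf A_{\sqrt L}f+O(L^{-1/2}\|f\|_\infty)$ and apply the maximal ergodic theorem.

**(B5)** Let $\|w\|_x=\sup_c|w(c)|/|\int_c\omega|$, the supremum being over saddle connections. This continuous norm defines a complete metric. Along a path of length $\ell$, the norm of a flat section changes by a factor at most $e^\ell$ [AGY, §2; AG, §5].

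Consequently, if $\|w\|_x\le1/4$, the segment from $x$ to $x+w$ exists and has length at most $2\|w\|_x$. From the definition, $\|b\|_x\le1$, and transport from $x$ to $g_tx$ changes norms by a factor at most $e^{|t|}$.

**(B6)** Real Rel is defined for all time on surfaces without horizontal saddle connections [BSW]. For almost every $x$, the class $b$ is nonzero on every integral relative cycle that does not annihilate $E$. This condition excludes horizontal saddle connections, and it persists under deformations that fix $b$. For such $x$, the flow of $v$ therefore carries a real segment $x+\alpha w$ to the segment $(x+Tv)+\alpha w$.

Finally, the forward Oseledets filtrations at $x$ and $x+isv$ agree for almost every $x$ at which the latter is defined. Indeed, $g_t(x+isv)=g_tx+ie^{-t}sv$ approaches $g_tx$ along returns to a compact set.

## 3. The criterion

**Lemma 4.** Let $V$ be $H$ or $\widehat H$. Suppose the Hodge operator norms of the transports $V_x\to V_{x+Tv}$, $T\in\mathbb R$, form a tight family of random variables on $(\mathcal M_1,m)$. Then the Hodge structure on $V$ is constant along $v$.

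*Proof.* Let $L(x)\subset V_x$ consist of the vectors with negative forward exponent. It is Lagrangian by (B2).

Fix $s\in\mathbb R$. By tightness and Fatou's lemma, for almost every $x$ the transport from $g_tx$ to $g_t(x+sv)$ is bounded along a sequence $t\to\infty$. Hence $L(x+sv)=L(x)$. The same holds for $x+isv$, by §2.

So on any rotation-invariant compact set, for each small $z\in\mathbb C$, we have $L(x+zv)=L(x)$ almost everywhere. Since $r_\theta(x+zv)=r_\theta x+e^{i\theta}zv$, Fubini's theorem gives, for almost every $x$,
$$L(r_\theta x)=L(r_\theta(x+zv))\quad\text{for almost every }\theta.\tag{2}$$

The spaces $V^{1,0}_{g_tr_\theta x}$ define a holomorphic map from the Teichmüller disc of $x$ to Siegel space, which is a bounded domain in a chart of the Lagrangian Grassmannian. We claim that its radial limit is $L(r_\theta x)\otimes\mathbb C$ for almost every $\theta$.

Suppose $\alpha_t\in V^{1,0}_{g_tr_\theta x}$ converges to $\alpha$ along a sequence. The Hodge norm of $\alpha_t$ at time $t$ is bounded, because it is computed from $\langle\alpha_t,\bar\alpha_t\rangle$. The Hodge norm of any $w\in L(r_\theta x)$ tends to zero. Thus $\langle\alpha,w\rangle=0$, and the claim follows because $L$ is Lagrangian.

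By (2), the bounded holomorphic maps attached to $x$ and $x+zv$ have the same radial limits almost everywhere, so they coincide. At the centre of the disc this gives $V^{1,0}_x=V^{1,0}_{x+zv}$. Continuity extends the equality to every $x$. ∎

*Proof of Theorem 1.* The isomorphism class of $A_x$ depends continuously on $x$, and it is not constant along $G$-orbits. If $v\in R_0$, it is invariant under the flow of $v$, so that flow is not ergodic.

Conversely, suppose $v\neq 0$ and its flow is not ergodic. Let $Z\ni v$ be given by [CW]. Monodromy along a leaf of $Z\otimes\mathbb C$ fixes $p(a)$. The monodromy group of $H$ is countable, and each nontrivial element fixes only a proper subspace. So along almost every leaf the monodromy is trivial on $H$, and hence on its Galois conjugates.

For $x,y$ in such a leaf, let $N(x,y)$ be the Hodge norm of the transport $\widehat H_x\to\widehat H_y$. Choose $x$ according to $m$, and then $y$ according to normalized volume on its leaf. The pair $(x+Tv,y)$ has the same law as $(x,y)$, and
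$$N(x,x+Tv)\le N(x,y)\,N(y,x+Tv).$$
This proves tightness, and Lemma 4 gives $v\in R_0$. In particular the foliation is ergodic when $R_0\ne R$.

By (B1), $x\mapsto(A_x,\omega)$ is an algebraic map to the moduli space of polarized abelian varieties with a holomorphic one-form. Along a path in a fibre, the absolute periods lie in a fixed countable group, so they are constant. Thus components of fibres lie in leaves. If $R_0=R$, leaves also lie in fibres. ∎

**Lemma 5.** If $k\ge2$ and the Hodge structure on $H$ is constant along $v$, then $v\in R_0$.

*Proof.* This is a tautology if $H=\widehat H$. In general, let $n_t(x)$ be the Hodge norm of the transport $H^0_x\to H^0_{g_tx}$. It is continuous and invariant under the flow of $v$. If $v\notin R_0$, Theorem 1 makes each $n_t$ constant, so $n_t=e^{(\lambda+o(1))t}$ everywhere.

Take a surface with a cylinder, with core curve $c$. The curve annihilates $H^0_x$ only if its nonzero symplectic dual in $H$ lies in the span of $p(a)$ and $p(b)$. Since $k\ge2$, a small perturbation avoids this.

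Rotate so that the cylinder is vertical, and choose $w\in H^0_x$ with $w(c)\neq0$. The squared Hodge norm of $w$ at $g_tx$ is at least $w(c)^2$ times the modulus of the cylinder, which grows like $e^{2t}$. This contradicts $\lambda<1$. ∎

## 4. Expansion along Rel lines

In §§4–6, assume $k\ge2$ and $v\notin R_0$. Give $H^0_x$ the quotient norm of $\|\cdot\|_x$, and also the dual norm
$$\|\xi\|^*_x=\sup\{|\langle\xi,w\rangle|:w\in E^0_x,\ \|w\|_x\le1\}.$$
Along Rel paths and $g_t$-orbits, both norms obey the distortion bounds of (B5). Put
$$\chi_t(x,\xi)=\frac1t\log\frac{\|\xi\|^*_{g_tx}}{\|\xi\|^*_x}\in[-1,1].$$

**Lemma 6.** For every $\eta>0$ and almost every $x$,
$$\lim_{t\to\infty}\ \sup_{\xi\in H^0_x\setminus0}\operatorname{Leb}\{|s|\le1:\chi_t(x+sv,\xi)\le\lambda-\eta\}=0 .$$

*Proof.* Let $F(x)\subset H^0_x$ be the subspace with forward exponent $-\lambda$. For a subspace $V\subset H^0_x$, put
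$$S_V=\{s\in\mathbb R:F(x+sv)\subset V\}.$$
We first show that $S_V$ is null for every proper $V$, adapting Furstenberg's minimal subspace argument.

The least dimension $d$ of a subspace with $\operatorname{Leb}S_V>0$ is $g_t$-invariant, hence almost everywhere constant. Suppose $d<2k-2$.

*An invariant subbundle.* Distinct $d$-dimensional subspaces have essentially disjoint sets $S_V$. Consider the points $x$ for which $0$ is a density point of one of these sets. They form a $g_t$-invariant set of positive measure, hence a conull set. Call the corresponding subspace $V(x)$. It is $g_t$-equivariant.

The proportion of $[-\rho,\rho]$ occupied by $S_{V(x)}$ tends to $1$ as $\rho\to0$. By $g_t$-invariance its distribution does not depend on $\rho$, so it equals $1$. By minimality, $V(x)$ is the essential span of the spaces $F(x+sv)$ over any interval of $s$.

Thus $V$ is invariant under the flow of $v$. It is also invariant in the direction $iv$, because $F$ is. So $V$ is almost everywhere flat along the leaves of $\mathbb Cv$. Since $G$ permutes these leaves, the same holds for $V_g(x):=V(gx)$, for each $g\in G$.

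*An invariant metric.* Let $\mathfrak j_x\subset\mathfrak{sp}(H^0_x)$ consist of the elements preserving $V_g(x)$ for almost every $g$. This is a $G$-invariant subbundle, so by (B3) it is an ideal. It is proper because $0<d<2k-2$, and therefore it is zero.

Choosing a random sequence and applying Fubini's theorem, we obtain $h_1,h_2,\ldots\in G$ with the following property. For almost every $x$, the tuple $(V_{h_1}(x),\dots,V_{h_n}(x))$ has finite stabilizer in $Sp(H^0_x)$ for some $n$. Take the least such $n$.

Real algebraic actions have locally closed orbits, and hence Borel cross-sections [Z]. By averaging over finite stabilizers, we get an equivariant Borel rule assigning an inner product to each such tuple. This produces a measurable inner product on $H^0$ that is preserved by the flow of $v$.

Since the flow preserves $m$, the Hodge norms of its transports on $H^0$ are tight. On the orthogonal complement, spanned by $p(a)$ and $p(b)$, transport is isometric. Lemmas 4 and 5 now give $v\in R_0$, a contradiction. So $S_V$ is null for every proper $V$.

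*Uniformity.* Let $t_n\to\infty$, and let unit vectors $\xi_n$ converge to $\xi$. Since $S_{\xi^\perp}$ is null, for almost every $s$ there is $\xi'\in F(x+sv)$ with $\langle\xi,\xi'\rangle\ne0$. Pairing $\xi_n$ with $\xi'$ shows that $\liminf\chi_{t_n}(x+sv,\xi_n)\ge\lambda$. Bounded convergence and compactness of the unit sphere finish the proof. ∎

## 5. Large deviations

An event depending on a large parameter $\tau$ holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(e^{-c\tau})$ for some $c>0$.

**Lemma 7.** For every $\eta>0$ there is $\eta'>0$ such that, if $B\subset\mathcal M_1$ is closed and $m(B)<\eta'$, then w.o.p.
$$\operatorname{Leb}\{r\in[0,\tau]:g_rx\in B\}\le\eta\tau .$$

*Proof.* Choose a compact symmetric neighbourhood $N$ of $1\in G$ with $m(NB)<\eta'$. The shadowing lemma for the geodesic flow of the hyperbolic plane gives a neighbourhood $N'$ with the following property. For $t\ge2$ and $h_0,h_1,\ldots\in N'$, there are $h\in G$ and times $0=t_0<t_1<\cdots$ with $|t_{j+1}-t_j-t|\le1$ and
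$$g_{t_j+r}h\in N g_r(h_{j-1}g_t)\cdots(h_0g_t)\qquad(0\le r\le t).\tag{3}$$

Take the $h_j$ independent, with a fixed smooth density supported in $N'$. Consider the stationary Markov chain $y_{j+1}=h_jg_ty_j$, where $y_0$ has law $m$, and let $P$ be its operator. By (B4), we can fix $t$ so large that $P^2$ has norm at most $\eta'/\eta$ on $L^2_0$.

Let $B'$ be the set of points whose orbit spends more than $\eta t/4$ of the time interval $[0,t]$ in $NB$. Then $m(B')\le4\eta'/\eta$, so
$$\|1_{B'}P^i1_{B'}\|\le5\eta'/\eta\qquad(i\ge2).$$
Any set of indices contains a subset of at least half its size with no two consecutive. Hence the probability that at least $\eta n/4$ of $y_0,\dots,y_{n-1}$ lie in $B'$ is at most
$$2^n(5\eta'/\eta)^{\eta n/8-1}.$$
This is $O(2^{-n})$ if $\eta'$ is small in terms of $\eta$.

Take $n=\lceil\tau/(t-1)\rceil$, and fix a sequence $(h_j)$ for which the exceptional $y_0$ have measure $O(2^{-n})$. For all other $y_0$, (3) shows that the orbit of $hy_0$ spends time at most
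$$n(\eta t/4+1)+(\eta n/4)(t+1)$$
in $B$ during $[0,\tau]$. This is at most $\eta\tau$ when $t$ and $\tau$ are large. Finally, $hy_0$ has law $m$. ∎

**Lemma 8.** Let $\varepsilon>0$, let $y$ have law $m$, and let $s$ be independent and uniform in $[0,1]$. Each of the following holds w.o.p.

1. The intersection form on $E_y$ has norm at most $e^{\varepsilon\tau}$. The quotient and dual norms on $H^0_y$ agree up to a factor $e^{\varepsilon\tau}$. So do $\|\cdot\|_y$ and $\|\cdot\|_{y+sv}$.
2. The transport $E^0_y\to E^0_{g_\tau y}$ and its inverse have norm at most $e^{(\lambda+\varepsilon)\tau}$.
3. For a given measurable nonzero section $\xi(y)\in H^0_y$, we have $\chi_\tau(y+sv,\xi(y))\ge\lambda-\varepsilon$. The constants do not depend on the section.

*Proof.* By Lemma 7, w.o.p. the orbit of $y$ enters a fixed compact set before time $\varepsilon\tau/10$. With (B5), this gives the first two assertions of item 1, and also $\|v\|_y\ll e^{\varepsilon\tau/10}$.

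Apply the last bound at $g_{-\varepsilon\tau/4}y$. It shows that the image of the segment $y+[0,1]v$ under $g_{-\varepsilon\tau/4}$ has length $o(1)$. Flowing forward again proves the third assertion.

For items 2 and 3, fix $\eta$ much smaller than $\varepsilon$, and $\eta_1>0$ with $\eta_1^\eta<1/4$. Let $t_0=\log q$, where $q$ is a large integer. Call $x$ *good* if:

* the segment $x+[-1,1]v$ exists and has length less than $\eta t_0$;
* the transport $E^0_x\to E^0_{g_{t_0}x}$ and its inverse have norm less than $e^{(\lambda+\eta)t_0}$;
* the supremum in Lemma 6, at time $t_0$, is less than $\eta_1$.

That supremum is upper semicontinuous in $x$, so the good set is open. Its measure tends to $1$ as $q\to\infty$. Fix $q$ so large that Lemma 7 applies to its complement.

For a *phase* $\phi\in[0,t_0)$, consider the times $\phi+jt_0$ in $[0,\tau]$. By Lemma 7, w.o.p. at least half of the phases are such that the orbit is bad at no more than $2\eta\tau/t_0$ of these times. Multiplying the bounds for the individual steps, and using (B5) at the bad ones, proves item 2.

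For item 3, fix $y$ and $\phi$, write $\xi=\xi(y)$, and put $z_j(s)=g_{\phi+jt_0}(y+sv)$. Partition $\mathbb R$ into nested *level $j$ intervals* of length $e^{-\phi}q^{-j}$. The map $z_j$ sends each level $j$ interval to a Rel segment of parameter length $1$.

Call step $j$ *slow at $s$* if $z_j(s)$ and $z_{j+1}(s)$ are good and $\chi_{t_0}(z_j(s),\xi)\le\lambda-3\eta$. Let $Y_j$ be the union of the level $j+1$ intervals that contain such an $s$.

By the first condition of goodness and (B5), we have $\chi_{t_0}(z_j(s'),\xi)\le\lambda-\eta$ for every $s'\in Y_j$. By the third condition, $Y_j$ occupies at most a proportion $\eta_1$ of every level $j$ interval. Hence, for any finite set $I$ of indices,
$$\operatorname{Leb}\Big([0,1]\cap\bigcap_{j\in I}Y_j\Big)\le2\eta_1^{|I|}.$$
So the parameters $s$ with at least $\eta n$ slow steps among the first $n$ have measure at most $2^{n+1}\eta_1^{\eta n}\le2^{1-n}$.

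Integrate over $y$ and $\phi$, with $n=\lceil\tau/t_0\rceil$. W.o.p. in $(y,s)$, more than half of the phases have fewer than $\eta n$ slow steps. Since $y+sv$ has law $m$, w.o.p. one of these phases also has at most $2\eta n$ bad times. Summing over the steps gives $\chi_\tau(y+sv,\xi)\ge\lambda-O(\eta)$. ∎

**Proposition 9.** Let $\varepsilon>0$, let $(x,s)$ have law $m\otimes\operatorname{Leb}_{[0,1]}$, and put $x'=x+se^\tau v$. W.o.p.:

* (a) the norms $\|\cdot\|_x$ and $\|\cdot\|_{x'}$ on $E^0$ agree up to a factor $e^{(2\lambda+\varepsilon)\tau}$;
* (b) there are $\xi,\xi'\in E^0_x$ with $\|\xi\|_x=\|\xi'\|_{x'}=1$ and $|\langle\xi,\xi'\rangle|\ge e^{(2\lambda-\varepsilon)\tau}$.

*Proof.* Put $y=g_{-\tau}x$, so that $x'=g_\tau(y+sv)$. Use Lemma 8 with $\varepsilon'=\varepsilon/4$. Part (a) follows from items 1 and 2, by transporting along $x\to y\to y+sv\to x'$.

Apply item 3 to an arbitrary section. Since $y+sv$ has law $m$, it follows that w.o.p. there is some $\xi_0\in H^0_y$ with $\chi_\tau(y,\xi_0)\ge\lambda-\varepsilon'$. Choose $\xi\in E^0_y$, measurably in $y$, with
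$$\|\xi\|_x=1,\qquad|\langle\xi_0,\xi\rangle|=\|\xi_0\|_x^*\geq e^{(\lambda-\varepsilon')\tau}\|\xi_0\|_y^*.$$
The quotient norm of $p(\xi)$ at $y$ is then at least $e^{(\lambda-\varepsilon')\tau}$. By item 1, $\|p(\xi)\|^*_{y+sv}\ge e^{(\lambda-3\varepsilon')\tau}$. Item 3, applied to the section $p(\xi)$, gives $\|p(\xi)\|^*_{x'}\ge e^{(2\lambda-4\varepsilon')\tau}$. This is (b). ∎

## 6. Proof of Theorem 2

We may assume that $f,h$ are real, have mean zero, and have Lipschitz norm at most $1$. Put
$$\mathcal C(T)=\int f(x)h(x+Tv)\,dm .$$

### Step 1: parameters

Since $0<\lambda<1$, we can fix $\mu$ with $1<\mu<(1+\lambda)/(2\lambda)$. For large $t$, set
$$\tau=\mu t,\qquad\rho=e^{-(1+\lambda+2\varepsilon)t},\qquad\delta=\rho\,e^{(2\lambda+2\varepsilon)\tau},\qquad D=e^{2t}\rho^2e^{(2\lambda-\varepsilon)\tau}.$$
Fix $\varepsilon>0$ so small that $\delta$ and $D^{-1}$ both decay exponentially in $t$.

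Fix $s\in[0,1]$, and put
$$x'=x+se^\tau v,\qquad F(x)=f(g_tx),\qquad F'(x)=h(g_tx').$$
Then $\int FF'\,dm=\mathcal C(se^{t+\tau})$.

Call $x$ *regular* if:

* it satisfies the condition in (B6) and both conclusions of Proposition 9;
* the intersection form has norm at most $e^{\varepsilon\tau}$ at $x$ and at $x'$;
* transport on $E^0$ for time $t$, starting from $x$ or from $x'$, has norm at most $e^{(\lambda+\varepsilon)t}$.

Put
$$\mathcal E_s=\delta+e^{-\varepsilon t}+m\{x\text{ is not regular}\}.$$
By §5, $\int_0^1\mathcal E_s\,ds$ decays exponentially in $t$. Below, $\approx$ denotes equality up to $O(\mathcal E_s)$.

### Step 2: two flows

On the bundle of triples $(x,w,w')$ with $w,w'\in E^0_x$, put $\sigma=\langle w,w'\rangle$. Define the partial flows
$$\Phi_\alpha(x,w,w')=(x+\alpha w,\ w,\ w'-\alpha\sigma b),$$
$$\Phi'_\beta(x,w,w')=(x+\beta w',\ w+\beta\sigma b,\ w'),$$
and put $U_r(x,w,w')=(u_rx,w,w')$. The correction terms keep both vectors in $E^0$ at the new point. All three maps preserve $\sigma$, and direct substitution gives
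$$\Phi'_\beta\circ\Phi_\alpha=\Phi_\alpha\circ U_{-2\alpha\beta\sigma}\circ\Phi'_\beta.\tag{4}$$

Give each $E^0_x$ the volume determined by the symplectic volume on $H^0_x$ and a fixed volume on $R$. Together with $m$, this defines a measure $\widetilde m$ on triples.

Both flows preserve $\widetilde m$. To see this, identify $E^0_x$ with $b^\perp/\mathbb Rb$. The map $\Phi_\alpha$ fixes $b$ and the classes of $w$ and $w'$. If $\tilde w\in b^\perp$ represents the class of $w$, it acts on the hyperplane $\{a:\langle a,b\rangle=1\}$ by
$$a\mapsto a+\alpha(\tilde w-\langle a,\tilde w\rangle b).$$
This affine map has determinant $1$, and the local conditional measures of $m$ on these hyperplanes are Lebesgue. The same argument applies to $\Phi'_\beta$.

### Step 3: an almost invariant probability measure

Define a probability measure $\nu$ on triples as follows. Choose $x$ according to $m$. Then choose $w$ and $w'$ independently and uniformly in the balls
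$$\{w\in E^0_x:\|w\|_x\le\rho\},\qquad\{w'\in E^0_x:\|w'\|_{x'}\le\rho\}.$$

Suppose $x$ is regular. By Proposition 9(a), both vectors have norm at most $\delta e^{-\varepsilon\tau}$ at both $x$ and $x'$. Let $\zeta$ be $\alpha w$ or $\beta w'$, with $|\alpha|,|\beta|\le1$.

By (B5) and (B6), the corresponding flow moves $x$ and $x'$ along segments of length $O(\delta)$. It identifies the fibres by $\xi\mapsto\xi-\langle\zeta,\xi\rangle b$. This identification preserves volume and distorts each of the two norms by a factor $1+O(\delta)$.

Therefore, outside a set of $\nu$-measure $O(\mathcal E_s)$, each flow is defined and changes the density $d\nu/d\widetilde m$ by a factor $1+O(\delta)$. So **$\Phi_\alpha$ and $\Phi'_\beta$ preserve $\nu$ up to $O(\mathcal E_s)$ in total variation.** The same holds for any bounded composition of them. We take a composed function to be zero where the composition is undefined.

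For regular $x$ we also have $g_t(x+\alpha w)=g_tx+\alpha e^tw$, with
$$\|e^tw\|_{g_tx}\le e^te^{(\lambda+\varepsilon)t}\rho=e^{-\varepsilon t}.$$
The same estimate holds for $w'$ at $x'$. Thus
$$F\circ\Phi_\alpha\approx F,\qquad F'\circ\Phi'_\beta\approx F'\qquad\text{in }L^1(\nu).\tag{5}$$

### Step 4: cancellation

By almost invariance of $\nu$ and (5),
$$\int FF'\,d\nu\approx\int\Big(\int_0^1F\circ\Phi'_\beta\,d\beta\Big)F'\,d\nu .$$
Apply the Cauchy–Schwarz inequality, expand the square, and use almost invariance again. This gives
$$|\mathcal C(se^{t+\tau})|^2\ll\int_{-1}^1|I(\beta)|\,d\beta+\mathcal E_s,\qquad I(\beta)=\int(F\circ\Phi'_\beta)\,F\,d\nu.\tag{6}$$

For $\alpha\in[0,1]$, change variables by $\Phi_\alpha$ and use (4) and (5):
$$I(\beta)\approx\int(F\circ\Phi'_\beta\circ\Phi_\alpha)(F\circ\Phi_\alpha)\,d\nu\approx\int(F\circ U_{-2\alpha\beta\sigma}\circ\Phi'_\beta)\,F\,d\nu .$$
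Average over $\alpha$, use $|F|\le1$, and remove $\Phi'_\beta$ by almost invariance. Since $g_tu_r=u_{e^{2t}r}g_t$, we obtain
$$|I(\beta)|\le\int\big|(\mathsf A_{-2\beta\sigma e^{2t}}f)(g_tx)\big|\,d\nu+O(\mathcal E_s).\tag{7}$$

For regular $x$, Proposition 9(b) says that the maximum of $e^{2t}|\sigma|$ on the product of the two balls is at least $D$.

A nonzero linear form on a symmetric convex body is smaller in modulus than $\theta$ times its maximum with probability $O(\theta)$, where the constant depends only on the dimension. Apply this first in $w$ and then in $w'$, with $\theta=D^{-1/8}$. It follows that $e^{2t}|\sigma|\ge D^{3/4}$ outside a set of $\nu$-measure $O(D^{-1/8}+\mathcal E_s)$.

So for $|\beta|\ge D^{-1/4}$, the horocycle average in (7) has length at least $D^{1/2}$ outside this set. The point $g_tx$ has law $m$, and (1) gives
$$|I(\beta)|\ll D^{-c}+\mathcal E_s$$
for some $c>0$. The remaining $\beta$ contribute $O(D^{-1/4})$ to (6).

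Integrate (6) over $s$ and write $S=e^{t+\tau}$. For some $c'>0$ and all large $S$,
$$\int_0^1|\mathcal C(sS)|^2\,ds\ll S^{-c'}.\tag{8}$$

### Step 5: removing the average

This is the shearing argument used by Marcus for horocycle flows. Substituting $x=g_ry$ in the definition of $\mathcal C$ gives
$$|\mathcal C(T)-\mathcal C(e^{-r}T)|\ll|r| .$$
Let $T>0$ be large and put $M=|\mathcal C(T)|$. Then $|\mathcal C|\ge M/2$ on a subinterval of $[0,2T]$ of length $\gg MT$. By (8) with $S=2T$, we get $M^3\ll T^{-c'}$. Negative $T$ follows by exchanging $f$ and $h$. ∎

## 7. Proof of Theorem 3

In rank one, the $G$-orbits are transverse to the leaves and of complementary dimension. Hence $G$ acts transitively on the set of leaves, as in [Y1]. Fix a generic $x_0$, and let $\Gamma\subset G$ be the stabilizer of its leaf. By Theorem 1 some leaf is dense. So all leaves are dense, and by transversality $\Gamma$ is dense in $G$.

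For $\gamma\in\Gamma$, a path in the $G$-orbit from $x_0$ to $\gamma x_0$ can be closed up inside the leaf. In the basis $p(a),p(b)$, the monodromy of this loop on $H$ is $\gamma$, up to transposition and inversion. By (B1), $\Gamma$ is therefore conjugate to a group of matrices with algebraic entries.

For such a dense subgroup, [BISG, Theorem A] gives a local spectral gap. This means that for every nonempty bounded open $B\subset G$ there are a constant $C_0$ and a finite set $S_0\subset\Gamma$ such that
$$\int_B|\psi|^2\le C_0\sum_{\gamma\in S_0}\int_B|\psi(g\gamma)-\psi(g)|^2\,dg$$
for all $\psi\in L^2(G)$ with $\int_B\psi=0$. We may take $S_0$ symmetric and containing $1$.

Let $A\subset B$ have Haar measure $|A|\le|B|/2$, and put $A'=A\cup(AS_0\setminus B)$. Apply the inequality to
$$\psi=1_{A'}-\frac{|A|}{|B|}\,1_{BS_0}.$$
The left side is at least $|A|/2$. Each integral on the right is at most $2|(AS_0^2\cap B)\setminus A|$. So, with $S=S_0^2$, there is $c>0$ such that
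$$|AS\cap B|\ge(1+c)|A|.\tag{9}$$

By transitivity and compactness, every $x\in K$ is joined by a leafwise path of bounded length to a point $h_xx_0$, where $h_x$ lies in a fixed compact subset of $G$. Give $G$ a right-invariant metric, and let $B$ contain the unit neighbourhood of that compact set.

Start from the $\varepsilon$-balls about $h_x$ and $h_y$, and iterate $A\mapsto AS\cap B$. By (9), after $O(\log1/\varepsilon)$ steps both sets occupy more than half of $B$, so they meet. By right invariance, there is a chain $q_0=h_x,q_1,\dots,q_n$ in a fixed bounded set with
$$n=O(\log1/\varepsilon),\qquad q_{j+1}\in q_jS,\qquad d(q_n,h_y)<2\varepsilon .$$

For each $\gamma\in S$, fix a leafwise path from $x_0$ to $\gamma x_0$. The images of these paths under the $q_j$ have bounded length. Together they join $h_xx_0$ to $q_nx_0$ inside a leaf.

Finally, apply $q_nh_y^{-1}$ to the path from $h_yx_0$ to $y$. This continues the path to $q_nh_y^{-1}y$, which is within $O(\varepsilon)$ of $y$. The total length is $O(\log1/\varepsilon)$. Rescaling $\varepsilon$ finishes the proof. ∎
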